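\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defi}{Definition}
\newtheorem{claim}{Claim}

\begin{document}
\title{Covering $r$-colored complete graphs with $r$ monochromatic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Pokrovskiy conjectured that the vertices of every $r$-edge-colored complete graph can be covered by $r$ monochromatic cycles, which are allowed to intersect. For large complete graphs we settle this conjecture for every $r$: it is true for $r\le 3$ and false for $r\ge 4$. We also show that the path covering conjecture of Gy\'arf\'as fails for every $r\ge 5$, even if $o(n)$ vertices may be left uncovered. The proof for three colors rests on the structure of colorings without an almost spanning, highly connected monochromatic subgraph.
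\end{abstract}

\section{Introduction}

In 1967 Gerencs\'er and Gy\'arf\'as~\cite{GG} observed that the vertex set of every $2$-edge-colored complete graph can be partitioned into two monochromatic paths. Gy\'arf\'as~\cite{G89} conjectured that with $r$ colors there is always a partition, or at least a cover, consisting of $r$ monochromatic paths. Erd\H{o}s, Gy\'arf\'as and Pyber~\cite{EGP} conjectured that there is even a partition into $r$ monochromatic cycles. As usual, the empty set, a vertex and an edge count as cycles. A survey of the area can be found in~\cite{survey}.

For two colors, Gy\'arf\'as~\cite{G83} found a cover and Bessy and Thomass\'e~\cite{BT} a partition with two cycles. For three colors, Gy\'arf\'as, Ruszink\'o, S\'ark\"ozy and Szemer\'edi~\cite{GRSS} used connected matchings to find three disjoint cycles missing $o(n)$ vertices. Pokrovskiy reduced the number of missed vertices to a constant~\cite{P23} and proved that three disjoint paths suffice~\cite{P14}. However, he also showed that the cycle partition conjecture is false for all $r\ge3$. In its place he conjectured that $r$ monochromatic cycles, \emph{not necessarily disjoint}, always cover all vertices~\cite{P14}.

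Recently, Li and Wang~\cite{LiWang} showed that a partition may need $(1-o(1))r\log\log r$ paths. Their construction also refutes two covering conjectures of Pokrovskiy, but it needs $r$ to be large. Liu and Wu~\cite{LiuWu} then showed that the path \emph{partition} conjecture already fails for four colors. These results do not decide the covering conjectures for a small number of colors.

\paragraph{Contribution} We determine for which $r$ Pokrovskiy's covering conjecture holds in large complete graphs. Our main result is the case of three colors.

\begin{theorem}\label{thm:main}
There is an $n_0$ such that for $n\ge n_0$ the vertices of every $3$-edge-colored $K_n$ can be covered by three monochromatic cycles.
\end{theorem}

Two cycles do not suffice~\cite{EGP}, and the three cycles cannot always be disjoint~\cite{P14}. With one more color the statement becomes false.

\begin{theorem}\label{thm:four}
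For all large $n$ there is a $4$-edge-colored $K_n$ whose vertices cannot be covered by four monochromatic cycles.
\end{theorem}

From five colors on, even the approximate version for paths fails.

\begin{theorem}\label{thm:five}
For every $r\ge5$ there is an $\varepsilon>0$ such that for all large $n$ there is an $r$-edge-colored $K_n$ in which any $r$ monochromatic paths, disjoint or not, miss at least $\varepsilon n$ vertices.
\end{theorem}

Together with~\cite{G83}, these results give the following.

\begin{cor}
Every sufficiently large $r$-edge-colored complete graph can be covered by $r$ monochromatic cycles if and only if $r\le 3$.
\end{cor}

\paragraph{Outline.} Section~\ref{sec:methods} contains our structural lemma and the tools for building cycles. In Section~\ref{sec:main} we prove Theorem~\ref{thm:main}. The structural lemma is proved in Section~\ref{sec:structure}, and Theorems~\ref{thm:four} and~\ref{thm:five} in Section~\ref{sec:lower}. Section~\ref{sec:conclusion} lists what remains open.

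\section{Methods}\label{sec:methods}

Until the end of Section~\ref{sec:structure} we consider a sequence of $3$-colored complete graphs, with vertex set $V$ and $n=|V|\to\infty$, and we pass to subsequences freely. A set is \emph{large} if it has size $\Omega(n)$ and \emph{small} if it has size $o(n)$. We may assume that each set we name is one or the other. Estimates stated for all vertices of a set are uniform. A $c$-neighbor, $c$-path or $c$-cycle is one in color $c$.

We use four classical facts. An $N$-vertex graph with $N\ge3$ and minimum degree at least $N/2$ is Hamiltonian (Dirac). So is a bipartite graph with $N\ge 2$ vertices on each side and minimum degree greater than $N/2$~\cite{MM}. An $N$-vertex graph without a $k$-vertex path has at most $kN/2$ edges~\cite{EG}. A graph with independence number $\alpha$ has a vertex partition into at most $\alpha$ cycles~\cite{Posa}. We also need two more recent theorems.

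\begin{theorem}[Pokrovskiy~\cite{P23}]\label{thm:sparse}
For $k\ge2$, every $k$-connected graph $G$ has a cycle $C$ such that $H=G-V(C)$ has maximum degree at most $|V(H)|/(k+1)+3$.
\end{theorem}

\begin{theorem}[Letzter~\cite{Letzter}]\label{thm:letzter}
For large $N$, every $2$-edge-colored $N$-vertex graph with minimum degree at least $3N/4$ has a vertex partition into two monochromatic cycles.
\end{theorem}

\subsection{Structure}

A pair $(X,Y)$ of disjoint large sets is \emph{$c$-full} if every vertex of either set is joined in color $c$ to all but $o(n)$ vertices of the other. By $\chi$ we denote a proper $3$-edge-coloring of the complete graph on $\{1,2,3,4\}$, so disjoint edges have the same color. Blow-ups of $\chi$ also play a special role in~\cite{GRSS,P14}.

\begin{lemma}\label{lem:structure}
Along a subsequence, either some color contains a $10$-connected subgraph on $n-o(n)$ vertices, or there are $\chi$ and a partition $V=V_0\cup\dots\cup V_4\cup Z$ such that
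\begin{enumerate}
\item $Z$ is small, $V_1,V_2,V_3$ are large and $|V_1|\ge|V_2|\ge|V_3|\ge|V_4|$; each of $V_0,V_4$ is large or empty, and at least one of them is empty,
\item $(V_i,V_j)$ is $\chi(ij)$-full whenever $1\le i<j\le4$ and $V_j\ne\emptyset$,
\item for $i\in\{1,2,3\}$, every vertex of $V_0$ has $o(n)$ neighbors of color $\chi(i4)$ in $V_i$,
\item for $i\in\{1,2,3\}$, every large $S\subseteq V_0$ sends $\Omega(n^2)$ edges of color $\chi(i4)$ to $V\setminus(S\cup V_i)$.
\end{enumerate}
\end{lemma}

The proof is given in Section~\ref{sec:structure}.

\subsection{Building Cycles}

Let $(X,Y)$ be $c$-full. A \emph{piece} for this pair is a $c$-path outside $X\cup Y$, each end of which is \emph{attached} to one of $X,Y$, in which it has $\Omega(n)$ $c$-neighbors. For a one-vertex piece we attach both ends to the same side.

\begin{lemma}\label{lem:weave}
Let $(X,Y)$ be $c$-full and let $o(n)$ disjoint pieces be given. Let $x$ be $|X|$ minus the number of pieces with both ends attached to $X$, and define $y$ likewise.
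\begin{enumerate}
\item[(a)] If $x\le y$, then some $c$-cycle contains $X$, all pieces, and all but $y-x$ vertices of $Y$. It can be chosen to contain any given $Y^*\subseteq Y$ with $|Y^*|\le|X|-\Omega(n)$.
\item[(b)] If $X^*\subseteq X$ and $Y^*\subseteq Y$ satisfy $|X^*|\le|Y|-\Omega(n)$ and $|Y^*|\le|X|-\Omega(n)$, then some $c$-cycle contains $X^*$, $Y^*$ and all pieces.
\end{enumerate}
\end{lemma}

\begin{proof}
Greedily extend each end of each piece by a vertex of the side to which it is attached. If the new ends lie on different sides, extend the end in $Y$ by one more vertex of $X$. Regard each resulting path as a single object on the side of its ends, and each unused vertex of $X\cup Y$ as an object on its own side. There are $y-x$ more objects on the side of $Y$ than on the side of $X$. As $y-x=|Y|-|X|+o(n)$, we can discard $y-x$ unused vertices of $Y\setminus Y^*$.

Join two objects on opposite sides if all edges between their ends have color $c$. This bipartite graph is balanced, has large sides, and each object misses only $o(n)$ objects of the other side. A Hamilton cycle in it proves (a). Part (b) follows from (a), exchanging $X$ and $Y$ if necessary.
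\end{proof}

The next lemma covers a small leftover with two cycles.

\begin{lemma}\label{lem:two}
Let the colors be red, blue and green. Let $A,B$ be disjoint, $|B|=o(|A|)$, and suppose that each vertex of $B$ has $o(|A|)$ red neighbors in $A$. Then $B$ can be covered by a blue and a green cycle.
\end{lemma}

\begin{proof}
For $v\in B$ let $\beta(v)$ and $\gamma(v)$ be the proportions of $A$ joined to $v$ in blue and in green. Consider the two largest values of $\beta(v)-1/2$ and the two largest values of $\gamma(v)-1/2$, counted with multiplicity. Choose $\theta\in\{10^{-3},\dots,10^{-7}\}$ such that none of these at most four numbers lies in $(\theta,10\theta]$. Let
\[B_1=\{v:\beta(v)>1/2+\theta\},\qquad B_2=\{v:\gamma(v)>1/2+\theta\},\qquad M=B\setminus(B_1\cup B_2).\]
On $M$ we have $\beta,\gamma\ge1/2-2\theta$. Join two vertices of $M$ if they have at least $\theta|A|$ common neighbors in $A$ in each of blue and green. Two vertices which are not joined have fewer than $5\theta|A|$ common blue neighbors in $A$. Since $3(1/2-2\theta)-15\theta>1$, this graph has independence number at most two. Partition it into two cycles $M_1,M_2$.

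Order $B_1$ so that its two vertices of largest $\beta$ come first and last. These vertices (or the only vertex of $B_1$) have $\beta>1/2+10\theta$. Insert this sequence into the cyclic order of $M_1$. Consecutive vertices now have at least $\theta|A|$ common blue neighbors in $A$. Placing distinct such neighbors between them gives a blue cycle through $B_1\cup M_1$. In the same way we get a green cycle through $B_2\cup M_2$.
\end{proof}

\subsection{Loss Function}\label{sec:loss}

Consider a partition from Lemma~\ref{lem:structure} with $V_0=\emptyset$. If the largest classes have almost the same size, a single vertex of $Z$ can decide whether a cycle covers a class. We therefore need exact counts.

For every $z\in Z$ and every $i$ with $V_i\neq\emptyset$ we fix one \emph{arc} $i\to j$ of $z$, where $j\ne i$. If possible, we choose $j$ such that $V_j\ne\emptyset$ and $z$ has at least $|V_i|/10$ neighbors of color $\chi(ij)$ in $V_i$. Otherwise $V_4=\emptyset$ and $z$ has at least $4|V_i|/5$ neighbors of color $\chi(i4)$ in $V_i$, and we choose $j=4$. An arc \emph{on} $ij$ is one of $i\to j$ and $j\to i$.

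\begin{defi}
Let $Z_{ij}$ be the set of vertices of $Z$ with the arc $i\to j$, and let $Z^*_{ij}\subseteq Z_{ij}$ consist of those with no arc into $i$. The \emph{loss} of $(i,j)$ is
\[\ell(i,j)=|V_j|-|V_i|+|Z^*_{ij}|-|Z_{ji}|.\]
\end{defi}

The loss measures how many vertices $V_i$ lacks in order to serve as partners for $V_j\cup Z^*_{ij}$. Note that $\ell(i,j)+\ell(j,i)\le0$. We will distribute sums of losses over single vertices. Knierim and Su~\cite{KS} use bookkeeping of this kind for graphs without large connected matchings.

\begin{lemma}\label{lem:loss}
Let $V_i\neq\emptyset$ and $j\ne i$.
\begin{enumerate}
\item[(a)] Let $Z'\subseteq Z_{ij}\setminus Z_{ji}$ satisfy $|V_j|-|Z_{ji}|\le|V_i|-|Z'|$. Then a monochromatic cycle contains $V_j\cup Z_{ji}\cup Z'$. If $V_j\neq\emptyset$, it misses $|V_i|-|V_j|+o(n)$ vertices of $V_i$ and can be chosen to contain any given small subset of $V_i$.
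\item[(b)] If $\ell(i,j)\ge0$, then a monochromatic cycle contains $V_i\cup Z_{ij}\cup Z_{ji}$ and misses $|V_j|-|V_i|+o(n)$ vertices of $V_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $V_j\neq\emptyset$, then (a) is Lemma~\ref{lem:weave}(a), with $Z_{ji}$ attached to $X=V_j$ and $Z'$ attached to $Y=V_i$. If $V_j=\emptyset$, then $Z_{ji}=\emptyset$ and any two vertices of $Z'$ have at least $3|V_i|/5$ common neighbors of color $\chi(ij)$ in $V_i$, so we find the cycle greedily. In (b) we have $V_j\ne\emptyset$ and $|V_i|-|Z_{ij}|\le|V_j|-|Z_{ji}|$. Apply (a) with $i,j$ exchanged and $Z'=Z_{ji}\setminus Z_{ij}$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

Suppose that Theorem~\ref{thm:main} is false. We apply Lemma~\ref{lem:structure} to a sequence of counterexamples and distinguish three cases.

\subsection*{Case 1: some color has an almost spanning $10$-connected subgraph}

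Let this color be red, let $K$ be a largest set inducing a $10$-connected red graph, and let $Z=V\setminus K$. Then $Z$ is small, and by maximality each of its vertices has at most nine red neighbors in $K$. By Theorem~\ref{thm:sparse}, some red cycle in $K$ leaves a set $H\subseteq K$ inducing red maximum degree at most $|H|/11+3$. If $H$ is large, the blue and green edges on $H\cup Z$ form a graph with minimum degree at least $3|H\cup Z|/4$. Then Theorem~\ref{thm:letzter} completes the cover.

So $H$ is small. Let $C$ be a longest red cycle of the whole graph. Then $B=V\setminus V(C)$ is small and nonempty. If every vertex of $B$ has at most $\sqrt{n|B|}$ red neighbors on $C$, we apply Lemma~\ref{lem:two} with $A=V(C)$.

Otherwise let $v\in B$ have more, and let $A$ be the set of successors on $C$ of its red neighbors. We use the standard argument from~\cite{CE}. The vertex $v$ has no red neighbor in $A$, since it could be inserted into $C$. If $w\in B\setminus\{v\}$ had red neighbors $p^+,q^+\in A$, then replacing the edges $pp^+,qq^+$ by the paths $pvq$ and $p^+wq^+$ would give a longer cycle. So Lemma~\ref{lem:two} applies again. In both situations three cycles cover $V$, a contradiction.

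\medskip
From now on we have a partition as in Lemma~\ref{lem:structure}.

\subsection*{Case 2: $|V_1|-|V_2|=\Omega(n)$ or $V_0$ is large}

We choose two or three \emph{active} full pairs of distinct colors, and a large set $T$.
\begin{itemize}
\item If $|V_1|-|V_2|=\Omega(n)$, take $W\subseteq V_1$ of size $|V_2|+\lfloor\frac12\min\{|V_1|-|V_2|,|V_3|\}\rfloor$. The active pairs are $(W,V_j)$ for all $j\ge2$ with $V_j\ne\emptyset$, and $T=V_0\cup(V_1\setminus W)$.
\item Otherwise the active pairs are $(V_i,V_j)$ for $1\le i<j\le3$, and $T=V_0$.
\end{itemize}
Call the colors of these pairs active, and let $\Pi_c$ be the vertex set of the active pair of color $c$. The sets $\Pi_c$ together cover $V\setminus(T\cup Z)$.

We assign each of their vertices to an active pair containing it, so that the assigned sets satisfy the inequalities of Lemma~\ref{lem:weave}(b). In the first situation we assign $V_j$ to $(W,V_j)$ and divide $W$ between $(W,V_2)$ and $(W,V_3)$ in the ratio $|V_2|:|V_3|$. This works since $|V_2|+\Omega(n)\le|W|\le|V_2|+|V_3|-\Omega(n)$. In the second we divide $V_i$ between $(V_i,V_j)$ and $(V_i,V_k)$ in the ratio $|V_j|:|V_k|$, using $|V_i|\le|V_j|+|V_k|-\Omega(n)$.

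We need two properties.
\begin{enumerate}
\item[(P1)] Every vertex outside $Z$ has $\Omega(n)$ $c$-neighbors in $\Pi_c$ for some active $c$.
\item[(P2)] For every active $c$, every large $S\subseteq T$ sends $\Omega(n^2)$ edges of color $c$ to $(T\setminus S)\cup\Pi_c$.
\end{enumerate}
Property (P1) follows from part 2 of Lemma~\ref{lem:structure} outside $V_0$. On $V_0$ it follows from part 3 with $i=1$, since $\chi(12)$ and $\chi(13)$ are active. Property (P2) follows from part 2 if $S\cap V_1$ is large. Otherwise $S\cap V_0$ is large and $V_4=\emptyset$. Write $c=\chi(i4)=\chi(jk)$. Then $V_j\cup V_k\subseteq T\cup\Pi_c$, and part 4 gives (P2).

Let $t=\lfloor(n/(|Z|+\sqrt n))^{1/4}\rfloor$, so $t\to\infty$. For each active $c$ put $L_c^0=\Pi_c$, and obtain $L_c^{m+1}$ from $L_c^m$ by adding all vertices of $T$ with at least $n/t$ $c$-neighbors in $L_c^m$. For some $m\le t$ at most $n/t$ vertices are added, and we set $L_c=L_c^m$. There are at most $2n^2/t$ edges of color $c$ between $T\setminus L_c$ and $L_c$, so $T\setminus L_c$ is small by (P2). Thus $A=T\cap\bigcap_cL_c$ contains all but $o(n)$ vertices of $T$.

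Put each vertex of $V\setminus Z$ into a set $R$ independently with probability $1/t$. By Chernoff's bound we can fix a small $R$ with the following property: whenever a vertex has at least $n/t$ $c$-neighbors in $A$ or in some $L_c^m$ with $m\le t$, at least $n/(2t^2)$ of them lie in $R$. Delete $R$ from the active pairs and from the assigned sets. The inequalities of Lemma~\ref{lem:weave}(b) still hold.

Take a maximal family of disjoint monochromatic paths in $A\setminus R$, each of an active color and with $\lceil\sqrt n\rceil$ vertices. Let $U$ be the rest of $A\setminus R$. It spans $O(n^{3/2})$ edges of active colors. If $z\in Z$ has at least $n/t$ $c$-neighbors in $A$ for some active $c$, add it to the family as a one-vertex path of one such color. Let $Z_0$ be the rest of $Z$.

We extend both ends of each $c$-path of the family through unused vertices of $R$, descending through the sets $L_c^m$ until we reach $L_c^0$. This is possible, since in total we need at most
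\[2(t+1)(|Z|+\sqrt n)<n/(2t^2)\]
vertices of $R$. The resulting paths are disjoint pieces for the active pairs.

If $U$ is small, put $U'=\emptyset$. If $U$ is large, then one color is inactive. Deleting $o(n)$ vertices from $U$ then gives a set $U'$ inducing minimum degree $|U'|-o(n)$ in the inactive color. By (P1), the unused vertices of $R$ and the vertices of $(T\setminus A)\cup(U\setminus U')$ are one-vertex pieces, and there are $o(n)$ of them. Hence Lemma~\ref{lem:weave}(b) covers $V\setminus(U'\cup Z_0)$ with one cycle of each active color.

If all three colors are active, then $U'=\emptyset$, and $Z_0=\emptyset$ because $A$ is large. Otherwise every vertex of $Z_0$ is joined in the inactive color to all but $o(n)$ vertices of $A$. One cycle of this color then covers $U'\cup Z_0$: by Dirac's theorem if $U'$ is large, and greedily through $A$ if $U'=\emptyset$. Again three cycles cover $V$, a contradiction.

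\subsection*{Case 3: $|V_1|-|V_2|=o(n)$ and $V_0=\emptyset$}

We use the notation of Section~\ref{sec:loss}. Call a class \emph{heavy} if its size is within $o(n)$ of the maximum class size.

\begin{claim}\label{cl:out}
For every $i$ with $V_i\ne\emptyset$ there is a $j$ with $\ell(i,j)\ge1$.
\end{claim}

\begin{proof}
Otherwise Lemma~\ref{lem:loss}(a) gives, for each $j\ne i$, a cycle $C_j$ containing $V_j\cup Z_{ji}\cup Z^*_{ij}$. Every vertex of $Z$ has an arc into $i$ or lies in some $Z_{ij}^*$, so these three cycles cover $V\setminus V_i$. Choose $j\in\{1,2\}\setminus\{i\}$ and $k\in\{1,2,3\}\setminus\{i,j\}$. As $V_j$ is heavy, $C_j$ misses only a small subset of $V_i$. We can choose $C_k$ to contain this subset, a contradiction.
\end{proof}

If $\ell(i,j)\ge1$, then $|V_j|\ge|V_i|-o(n)$ and $\ell(j,i)<0$. Starting from $1$ and applying Claim~\ref{cl:out} repeatedly, we find a directed cycle $Q$ on three or four indices of heavy classes, with $\ell(i,j)\ge1$ for each of its edges $(i,j)$. From here on we relabel the classes freely, but always so that $V_1,V_2,V_3$ are heavy.

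Call $z\in Z$ a \emph{$c$-bridge} if it has arcs on both edges to which $\chi$ gives color $c$.

\begin{claim}\label{cl:bridge}
For every color $c$ there is at most one $c$-bridge.
\end{claim}

\begin{proof}
Suppose that $z,z'$ are two $c$-bridges. We may assume $c=\chi(12)=\chi(34)$. Both have an arc on $12$. So we can greedily build a $c$-path $P$ from $z$ to $z'$ whose interior lies in $V_1\cup V_2$ and contains at least half of each of these classes.

There is a $c$-cycle containing $P$, all of $Z_{34}\cup Z_{43}$, and one of $V_3,V_4$, where the other class is heavy. Indeed, if $V_4\ne\emptyset$, then $P$ and the other vertices of $Z_{34}\cup Z_{43}$ are pieces for $(V_3,V_4)$, and we apply Lemma~\ref{lem:weave}(a). If $V_4=\emptyset$, we link $P$ and the other vertices of $Z_{34}$ through common neighbors in $V_3$. Exchanging $3$ and $4$ if necessary, we may assume that the cycle contains $V_4$ and that $V_3$ is heavy.

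All remaining vertices of $Z$ lie in $Z_{31}\cup Z_{32}$. By Lemma~\ref{lem:weave}(b), one cycle contains $V_1\setminus V(P)$, $Z_{31}$ and half of $V_3$. Another contains $V_2\setminus V(P)$, $Z_{32}$ and the other half. This is a contradiction.
\end{proof}

We now distribute the loss along $Q$ over the vertices of $Z$. Let
\[\ell(z)=|\{(i,j)\in E(Q):z\in Z^*_{ij}\}|-|\{(i,j)\in E(Q):z\in Z_{ji}\}|.\]
The class sizes cancel around $Q$, so
\begin{equation}\label{eq:sum}
\sum_{z\in Z}\ell(z)=\sum_{(i,j)\in E(Q)}\ell(i,j)\ge|E(Q)|.
\end{equation}
By definition, no vertex lies in the sets $Z^*_{ij}$ of two consecutive edges of $Q$.

\begin{claim}
$Q$ is a triangle.
\end{claim}

\begin{proof}
Suppose that $Q=1\to2\to3\to4\to1$, and take indices modulo $4$. Let $\ell(z)>0$, say $z\in Z^*_{i,i+1}$. Then $z$ has the arc $i+2\to i+3$. This is clear if $z\in Z^*_{i+2,i+3}$. Otherwise $z$ has no arc running backwards along $Q$ and no arc into $i$, which leaves only this choice at $i+2$. So $z$ is a bridge for the color of the edge $(i,i+1)$.

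Only two colors occur on $Q$, and $\ell(z)\le2$ for all $z$. By Claim~\ref{cl:bridge} and~\eqref{eq:sum}, the bridges for these colors are vertices $z_1\in Z^*_{12}\cap Z^*_{34}$ and $z_2\in Z^*_{23}\cap Z^*_{41}$. As $z_1$ has no arc into $1$ or $3$, it has the arc $2\to4$. Similarly $z_2$ has the arc $1\to3$.

If all four arcs of a vertex were on edges of $Q$, two of them would be on opposite edges. The vertex would then be $z_1$ or $z_2$, which is impossible. Hence every vertex of $Z$ has an arc on $13$ or on $24$. All four classes are heavy. So Lemma~\ref{lem:weave}(a), applied to $(V_1,V_3)$ and to $(V_2,V_4)$, gives two cycles covering everything except a small subset of $V_i\cup V_j$, for some $i\in\{1,3\}$ and $j\in\{2,4\}$. Lemma~\ref{lem:weave}(b) covers this subset with a third cycle, a contradiction.
\end{proof}

So let $Q=1\to2\to3\to1$. If $V_4\ne\emptyset$, then by Claim~\ref{cl:out} we may rotate the labels $1,2,3$ so that $\ell(4,2)\ge1$. Below, $i+1$ and $i+2$ are taken cyclically in $\{1,2,3\}$.

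Any two edges of $Q$ are consecutive, so $\ell(z)\le1$ for all $z$. If $\ell(z)=1$, then $z\in Z^*_{i,i+1}$ for some $i$, and $z$ has no arc running backwards along $Q$. Its arc at $i+2$ is therefore $i+2\to4$, so $z$ is a bridge for the color of $(i,i+1)$. By Claim~\ref{cl:bridge} and~\eqref{eq:sum} there is exactly one such vertex $z_i$ for each $i$, and all three edges of $Q$ have loss exactly $1$.

Lemma~\ref{lem:loss} now gives three cycles.
\begin{itemize}
\item The first contains $V_2\cup Z_{23}\cup Z_{32}$ and all but a small subset of $V_3$, by part (b).
\item The second contains $V_4\cup Z_{24}\cup Z_{42}$, by part (b) if $V_4\ne\emptyset$ and by part (a) otherwise. In particular it contains $z_3$, which has the arc $2\to4$.
\item The third contains $V_1\cup Z_{13}\cup(Z^*_{31}\setminus\{z_3\})$ and the part of $V_3$ missed by the first. It exists by part (a), since $\ell(3,1)=1$.
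\end{itemize}
Suppose that a vertex $z$ is still uncovered. Then $z\in Z$, and $z$ has no arc on $23$ or $24$, so it has the arc $2\to1$. It does not have the arc $1\to3$. If it had no arc on $34$, it would lie in $Z^*_{31}$ and be covered. Thus $z$ is a $\chi(12)$-bridge, and $z=z_1$ by Claim~\ref{cl:bridge}. But $z_1$ has no arc into $1$. So the three cycles cover $V$, and this contradiction proves Theorem~\ref{thm:main}.\qed

\section{Proof of Lemma~\ref{lem:structure}}\label{sec:structure}

Suppose that the first alternative holds along no subsequence. Then there is a $\gamma\in(0,1)$ such that, for large $n$, every monochromatic $10$-connected subgraph has at most $(1-\gamma)n$ vertices.

Fix a color $c$ and start with $U_c=V$. As long as $|U_c|>(1-\gamma)n$, the graph of color $c$ on $U_c$ has a separator with at most nine vertices. Remove from $U_c$ a smallest component $S$ left by this separator. Then $|S|\le|U_c|/2$, and $S$ sends at most $9|S|$ edges of color $c$ to the rest of $U_c$. When the process stops, $U_c$ and $V\setminus U_c$ are both large, and at most $9n$ edges of color $c$ join them.

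The three cuts divide $V$ into cells indexed by $\{0,1\}^3$. Cells which differ in coordinate $c$ are joined by $o(n^2)$ edges of color $c$. Hence no two large cells are antipodal. Also, the large cells do not all lie in one face of the cube. So two of them are at distance two, say $100$ and $010$. Some large cell has last coordinate $1$, and it must be $001$ or $111$. Either way three large cells are at mutual distance two, and by symmetry they are $V_1=100$, $V_2=010$ and $V_3=001$. The only other candidates are $V_0=000$ and $V_4=111$, and at most one of these is large. Move all small cells to $Z$. Then parts 2 and 3 hold up to $o(n^2)$ exceptional edges.

Suppose that $V_0$ is large, and fix $\beta>0$ with $|V_1|,|V_2|,|V_3|\ge\beta n$. A \emph{frame} is a subsequence together with partitions $V=V_0\cup\dots\cup V_3\cup Z$ such that $Z$ is small, $|V_1|,|V_2|,|V_3|\ge\beta n$, parts 2 and 3 hold up to $o(n^2)$ edges, and $|V_0|/n$ converges. Let $\mu$ be the infimum of these limits. Take frames whose limits tend to $\mu$ and pick a sufficiently late member of each. This gives a frame with limit $\mu$, which we use from now on. If $\mu=0$, move $V_0$ to $Z$.

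This frame satisfies part 4. Otherwise, along a subsequence, some large $S\subseteq V_0$ sends $o(n^2)$ edges of color $\chi(i4)$ to $V\setminus(S\cup V_i)$. For $j\in\{1,2,3\}\setminus\{i\}$, almost all edges between $S$ and $V_j$ then avoid both $\chi(i4)$ and $\chi(j4)$, so they have color $\chi(ij)$. Moving $S$ to $V_i$ gives a frame with a smaller limit, a contradiction.

Finally, let $\eta n^2$ bound the number of exceptional edges, where $\eta\to0$. Move the $o(n)$ vertices incident to more than $\sqrt\eta\,n$ of them to $Z$. This gives parts 2 and 3 and preserves part 4. Ordering the classes by size gives part 1.\qed

\section{Proof of Theorems~\ref{thm:four} and~\ref{thm:five}}\label{sec:lower}

We use \emph{labels} $a,a'$ of color $1$, labels $b,b'$ of color $2$, and so on up to $e,e'$ of color $5$. The vertices are divided into classes, and each class has a list containing one label of each color. Every edge receives a label from the lists of both its ends, and takes the color of this label. Consequently, all edges of a monochromatic path have the same label.

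There are four main classes.
\[
\begin{array}{c|c|c|c|c}
\text{class}&S_1&S_2&S_3&S_4\\\hline
\text{size}&5m&4m&3m&3m\\
\text{list}&a,b',c',d',e&a',b',c,d,e'&a,b,c,d',e'&a,b,c',d,e'
\end{array}
\]
Edges inside $S_1$ and from $S_1$ to $S_3\cup S_4$ get label $a$. Edges inside $S_3\cup S_4$ get $b$. Edges inside $S_2$ and from $S_2$ to $S_1$ get $b'$. Edges from $S_2$ to $S_3$ get $c$, and edges from $S_2$ to $S_4$ get $d$.

After these come classes $T_1,T_2,\dots$ with $|T_j|=\lfloor m/(10r)^j\rfloor$. Forcing colors by classes of geometrically decreasing size goes back to~\cite{EGP}. Each $T_j$ has a subset $U_j$ of its list which meets the list of every earlier class. All edges inside $T_j$ and from $T_j$ to earlier classes get labels from $U_j$.
\[
\begin{array}{c|l|l}
j&U_j&\text{list of }T_j\\\hline
1&\{b',c',d'\}&\text{that of }S_1\\
2,3,4&\{a',c',d'\},\ \{a',b,c'\},\ \{a',b,d'\}&a',b,c',d',e\\
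5&\{c',e'\}&\text{that of }S_4\\
6&\{d',e'\}&\text{that of }S_3\\
7,8,9,10&\{c,d,e\},\ \{b,d,e\},\ \{b,c,e\},\ \{a',b,e\}&a',b,c,d,e
\end{array}
\]
This defines a $5$-colored complete graph $H_5$. For $H_4$ we keep only $T_1,\dots,T_4$ and drop $e,e'$ from the lists. For $H_r$ with $r>5$ we add new labels $f_6,\dots,f_r$, of colors $6,\dots,r$, to all lists. For each $f_i$ we then append a class $T_j$ with the list of $S_1$ and $U_j=\{f_i\}$. Adding $O_r(1)$ vertices to $S_1$, we obtain every large order $n$.

\begin{lemma}\label{lem:labels}
For $r\ge4$ there is an $\varepsilon>0$ such that the following holds for large $n$. Suppose that at most $r$ monochromatic paths miss fewer than $\varepsilon n$ vertices of $H_r$. Let $F$ be the multiset of labels of those paths which have an edge. Then
\begin{enumerate}
\item[(i)] $F$ meets every $U_j$,
\item[(ii)] $F$ contains $a$, or contains $b'$ at least twice,
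\item[(iii)] $F$ contains $b'$, or has at least two members from $\{c,d\}$,
\item[(iv)] $F$ contains $b$, or has at least two members from $\{a,c,d\}$,
\item[(v)] $F$ has at least three members from $\{a,b,b',c,d\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N_\lambda(X)$ be the set of vertices joined to some vertex of $X$ by an edge labeled $\lambda$. A path with label $\lambda$ contains at most $|N_\lambda(X)|+1$ vertices of $X$, since their successors are distinct. So at least
\[|X|-\sum_{\lambda\in F}|N_\lambda(X)|-r\]
vertices of $X$ are missed. If (i) fails for $j$, take $X=T_j$. Only later classes contribute to the sum, which is thus at most $|T_j|/9+1$.

For (ii), (iii) and (iv) take $X=S_1$, $S_2$ and $S_3\cup S_4$, of sizes at least $5m$, $4m$ and $6m$. If the condition in question fails, the main classes contribute at most $4m$, $3m$ and $5m+O_r(1)$, respectively. The other classes contribute at most $m/9$. In each case $\Omega_r(n)$ vertices are missed, a contradiction for small $\varepsilon$.

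If $b'\notin F$, then (v) follows from (ii) and (iii). If $b'\in F$ and (v) fails, then by (ii) the members of $F$ from $\{a,b,b',c,d\}$ are $b',a$ or $b',b'$. Both violate (iv).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Consider a cover of $H_4$ by at most four monochromatic paths. By (v), and (i) for $U_2$, we have $|F|=4$. We claim that the four colors are not distinct. Otherwise (ii) gives $a\in F$, so $a'\notin F$. If $b'\notin F$, then $c,d\in F$ by (iii), and $F$ misses $U_1$. If $b'\in F$, then $b\notin F$, so $c\in F$ or $d\in F$ by (iv). Then $F$ misses $U_3$ or $U_4$. This proves the claim.

We now use a device of Pokrovskiy~\cite{P14}. Add vertices $z_1,\dots,z_4$, join $z_i$ to all of $H_4$ in color $i$, and give $z_iz_j$ a color other than $i$ and $j$. No edge of color $i$ leaves $V(H_4)\cup\{z_i\}$. Suppose that four monochromatic cycles cover the new graph. Deleting the new vertices yields a cover of $H_4$ by at most four monochromatic paths. As $|F|=4$, every cycle has an edge in $H_4$. So a cycle of color $i$ contains no new vertex other than $z_i$. All new vertices are covered, so the four colors are distinct, contradicting the claim.
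\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:five}]
Suppose that $r$ monochromatic paths miss fewer than $\varepsilon n$ vertices of $H_r$. By (i), $F$ contains $f_6,\dots,f_r$, so it has at most five further members. The sets $U_2,U_5,U_6$ have no common label, so at least two members come from $\{a',c',d',e'\}$. By (v), exactly two do, exactly three come from $\{a,b,b',c,d\}$, and $e\notin F$.

As $F$ meets $U_7,U_8,U_9$, it contains two distinct labels among $b,c,d$. By (ii) the third of the three members is $a$, and by (iii) the other two are $c$ and $d$. Now $U_{10}$ forces $a'\in F$, and $U_1$ forces the last member to be $c'$ or $d'$. Then $F$ misses $U_6$ or $U_5$, a contradiction.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We showed that $r$ monochromatic cycles cover every large $r$-colored complete graph exactly when $r\le3$. Our proof for three colors needs $n$ to be large, and we do not know whether Theorem~\ref{thm:main} holds for all $n$.

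The path covering conjecture holds for $r\le3$ by~\cite{GG,P14} and fails for $r\ge5$ by Theorem~\ref{thm:five}, so only $r=4$ remains open. The graph $H_4$ shows that a positive answer could not always use four paths of distinct colors. It would also be interesting to know whether five cycles always suffice for four colors.

\begin{thebibliography}{99}
\bibitem{BT} S.~Bessy and S.~Thomass\'e. Partitioning a graph into a cycle and an anticycle, a proof of Lehel's conjecture. \emph{J. Combin. Theory Ser. B}, 100:176--180, 2010.
\bibitem{CE} V.~Chv\'atal and P.~Erd\H{o}s. A note on Hamiltonian circuits. \emph{Discrete Math.}, 2:111--113, 1972.
\bibitem{EG} P.~Erd\H{o}s and T.~Gallai. On maximal paths and circuits of graphs. \emph{Acta Math. Acad. Sci. Hungar.}, 10:337--356, 1959.
\bibitem{EGP} P.~Erd\H{o}s, A.~Gy\'arf\'as, and L.~Pyber. Vertex coverings by monochromatic cycles and trees. \emph{J. Combin. Theory Ser. B}, 51:90--95, 1991.
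\bibitem{GG} L.~Gerencs\'er and A.~Gy\'arf\'as. On Ramsey-type problems. \emph{Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math.}, 10:167--170, 1967.
\bibitem{G83} A.~Gy\'arf\'as. Vertex coverings by monochromatic paths and cycles. \emph{J. Graph Theory}, 7:131--135, 1983.
\bibitem{G89} A.~Gy\'arf\'as. Covering complete graphs by monochromatic paths. In \emph{Irregularities of Partitions}, pages 89--91. Springer, 1989.
\bibitem{survey} A.~Gy\'arf\'as. Vertex covers by monochromatic pieces -- a survey of results and problems. \emph{Discrete Math.}, 339:1970--1977, 2016.
\bibitem{GRSS} A.~Gy\'arf\'as, M.~Ruszink\'o, G.~N. S\'ark\"ozy, and E.~Szemer\'edi. Partitioning 3-colored complete graphs into three monochromatic cycles. \emph{Electron. J. Combin.}, 18(1), 2011.
\bibitem{KS} C.~Knierim and P.~Su. Improved bounds on the multicolor Ramsey numbers of paths and even cycles. arXiv:1801.04128, 2018.
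\bibitem{Letzter} S.~Letzter. Monochromatic cycle partitions of $2$-coloured graphs with minimum degree $3n/4$. \emph{Electron. J. Combin.}, 26(1), 2019.
\bibitem{LiWang} H.~Li and L.~Wang. Superlinear lower bounds for monochromatic path partitions. arXiv:2608.09895, 2026.
\bibitem{LiuWu} Z.~Liu and C.~Wu. Four-colour counterexamples for monochromatic path partitions. arXiv:2611.06362, 2026.
\bibitem{MM} J.~Moon and L.~Moser. On Hamiltonian bipartite graphs. \emph{Israel J. Math.}, 1:163--165, 1963.
\bibitem{P14} A.~Pokrovskiy. Partitioning edge-coloured complete graphs into monochromatic cycles and paths. \emph{J. Combin. Theory Ser. B}, 106:70--97, 2014.
\bibitem{P23} A.~Pokrovskiy. Partitioning a graph into a cycle and a sparse graph. \emph{Discrete Math.}, 346, 2023.
\bibitem{Posa} L.~P\'osa. On the circuits of finite graphs. \emph{Magyar Tud. Akad. Mat. Kutat\'o Int. K\"ozl.}, 8:355--361, 1963.
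\end{thebibliography}
\end{document}
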